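\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\one}{{\bf 1}}
\newcommand{\m}{\mathfrak m}
\newcommand{\wt}{{\rm wt}\,}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\Eu}{{\rm Eu}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\Large\bf On quasi-lisse vertex operator algebras, their conformal vectors and their associated varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study simple $\N$-graded vertex operator algebras whose associated variety has finitely many symplectic leaves. We show that every such algebra, in particular every $C_2$-cofinite one, becomes self-dual and of CFT type after a shift of its conformal vector. We then prove that its associated variety is irreducible. This establishes a conjecture of Arakawa and Moreau, with no assumption of self-duality and no condition on the subspace of weight zero.
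\end{abstract}

\section{Introduction}
Let $V=\bigoplus_{n\in\N}V_n$ be a vertex operator algebra. The quotient $R=V/C_2(V)$ is a Poisson algebra \cite{zhu}, and its reduced spectrum $X_V$ is the associated variety of $V$ \cite{ara}. One calls $V$ {\em quasi-lisse} if $R$ is finitely generated and $X_V$ has finitely many symplectic leaves \cite{ak}. This class contains the $C_2$-cofinite algebras and the admissible affine vertex algebras.

Arakawa and Moreau conjectured that $X_V$ is irreducible whenever $V$ is simple and quasi-lisse with $V_0=\C\one$ (\cite{am1}, Conjecture 1(2); \cite{am2}, Conjecture 1). This is the analogue of Joseph's irreducibility theorem for primitive ideals (\cite{jos}, cf. \cite{gin}). In \cite{am2} they checked it, case by case, for the examples known at the time. More recently, Shan, Yan and Zhao conjectured a description of $X_V$ for simple affine vertex algebras \cite{syz}, and Riesen determined the associated varieties of finite orbifolds \cite{rie}.

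The conjecture does not assume that $V$ is self-dual, and this leads to a second problem. Dong and Mason \cite{dm-shift} showed that replacing $\omega$ by $\omega+L(-1)h$, with $h\in V_1$, produces many regular vertex operator algebras that are not self-dual or not of CFT type. Mason and Yamskulna \cite{my} found a de Rham type structure on $V_0$ under the hypothesis that $V$ is such a shift of a self-dual algebra of CFT type. It is natural to ask whether anything other than a shift can occur (see also \cite{mor} on conformal vectors).

In this paper we solve both problems. Let $V$ be any simple $\N$-graded quasi-lisse vertex operator algebra. We prove that $V$ has a conformal vector $\omega'=\omega+L(-1)h-L(-1)^2e$, with $h\in V_1$ and $e\in V_0$, for which it is $\frac12\N$-graded, self-dual and of CFT type (Theorem \ref{tshift}). The last term affects neither $L(-1)$ nor $L(0)$, so the grading of $V$ is always a shifted one. We then prove that $X_V$ is irreducible (Theorem \ref{tmain}). We do not treat algebras with negative weights, nor the companion conjecture of \cite{am1} on equidimensionality without the quasi-lisse condition.

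Our method is modeled on the work of Li and Wang \cite{lw} on vertex algebras of possibly degenerate lattices. They view such an algebra and its modules as modules for a Heisenberg algebra. Extending a theorem of Lepowsky and Wilson (see \cite{flm}, Theorem 1.7.3), they show that local finiteness of the annihilation operators forces complete reducibility, each irreducible summand $M(1,\lambda)$ being generated by a joint eigenvector. The Heisenberg part then splits off as a tensor factor, and what remains is controlled by zero modes. A quasi-lisse algebra need not contain free fields, but its completion at a point of $X_V$ does. We split them off in the same way and control the remaining factor by the zero mode of what is left of $\omega$. Joint eigenvectors like those of $M(1,\lambda)$ are then used to compare two components of $X_V$.

Several other ideas have precedents. The use of trace functions to constrain $V_1$ is due to Dong and Mason \cite{dm-eff}. Our splitting is a vertex algebra version of the Weinstein decomposition (cf. \cite{kal}), of the kind predicted in \cite{bmr}, and its proof uses the cohomology of \cite{bkv}. The removal of poles of a symplectic form by a positive weight is as in \cite{nam}. For the Virasoro algebra, pairings of joint eigenvectors are the irregular blocks of \cite{gai}.

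The plan of the paper is as follows. In Section 2, we shift the conformal vector. In Section 3, we split off a Heisenberg factor at a point of $X_V$. In Section 4, we use the splitting to show that the symplectic form has no poles. In Section 5, we prove irreducibility.

\section{Shifts of the conformal vector}
In this section $V=\bigoplus_{n\in\N}V_n$ is a simple vertex operator algebra with conformal vector $\omega$. We write $Y(a,x)=\sum a_nx^{-n-1}$ and $\D=L(-1)$.

\begin{de}
A $\frac12\N$-graded vertex operator algebra is of {\em strong CFT type} if its weight-zero subspace is $\C\one$ and $L(1)$ vanishes on its weight-one subspace.
\end{de}

Under the product $a_{-1}b$, the space $V_0$ is a local commutative algebra \cite{dm-local}. Let $\mathfrak n$ be its maximal ideal, and let $\varepsilon:V\to\C$ be the linear function with $\varepsilon(\one)=1$ that vanishes on $\mathfrak n$ and on $V_n$ for $n>0$. A grading-preserving derivation $\delta$ of $V$ maps $V_0$ into the nilradical $\mathfrak n$, so $\varepsilon\delta=0$. Set
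$$B(a,b)=\varepsilon(Y(a,x)b)|_{x=1}.$$
For $b\ne0$ the vectors $a_nb$ span $V$ \cite{dm-galois}. By skew symmetry and $\varepsilon\D=0$, it follows that $B(a,V)\neq0$ for every nonzero homogeneous $a$.

\begin{lem}\label{lmin}
Fix $m\in\N$. Let $P$ be an operator of degree $-1$ on $V$, and let $K_n$ $(n\in\N)$ be operators on $V_m$ with
$$B(K_na,b)+B(Pa,b)+B(a,Pb)=0\quad\mbox{ for }a\in V_m,\ b\in V_n.$$
Let $0\ne U\subset V_m$ be killed by $P$ and stable under all $K_n$. If $n$ is the least integer with $B(U,V_n)\ne0$, then $K_n$ is singular on $U$.
\end{lem}

\begin{proof}
The identity and the choice of $n$ give $B(K_nU,V_n)=0$, so $K_nU\ne U$.
\end{proof}

For $u,v\in V_1$ set $\langle u,v\rangle=\varepsilon(u_1v)$, a symmetric and possibly degenerate form. For $e\in V_0$ we have
\begin{equation}\label{eV0}
(\D e)_0=0,\qquad\langle\D e,v\rangle=-\varepsilon(e_0v)=\varepsilon(v_0e)=0,\qquad L(1)\D e=0.
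\end{equation}
Given $u\in V_1$, let $V^c=\bigoplus_m V^c_m$ be the generalized eigenspaces of $u_0$. Skew symmetry gives
\begin{equation}\label{eskew}
u_0u=\tfrac12\D u_1u,\qquad u_0\omega=-\tfrac12\D^2L(1)u.
\end{equation}
So the components of $u$ and $\omega$ outside $V^0$ lie in $\D V_0$ and $\D^2V_0$ respectively. By (\ref{eV0}), replacing $u$ by its component in $V^0$ does not change $u_0$, $\langle u,\cdot\rangle$ or $L(1)u$. We always make this replacement. Every $u_n$ then preserves each $V^c$.

\begin{lem}\label{lnil}
If $u\in V_1$ and $\langle u,V_1\rangle=0$, then $u_0$ is locally nilpotent.
\end{lem}

\begin{proof}
We have $\varepsilon u_1=0$ and $[u_1,Y(a,x)]=xY(u_0a,x)+Y(u_1a,x)$. Hence Lemma \ref{lmin} applies with $P=u_1$ and $K_n=u_0$. Taking for $U$ the lowest weight subspace of a nonzero $V^c$, we get $c=0$.
\end{proof}

\begin{prop}\label{ptrace}
Assume that $R/\{R,R\}$ is finite-dimensional. If $u\in V_1$ and $\langle u,V_1\rangle=0$, then $\varepsilon(L(1)u)=0$.
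\end{prop}

\begin{proof}
Since $u_1u\in\mathfrak n$ and $u_0\mathfrak n\subset\mathfrak n$, the modes of $u$ and of the elements of $\mathfrak n$ span a Lie algebra $\mathfrak l$. Let $A=U(\mathfrak l)\one$, the vertex subalgebra generated by $u$ and $V_0$. By the P-B-W theorem, $\mathfrak lA=A\cap\ker\varepsilon$. So $\varepsilon$ is a homomorphism from $A$ to the trivial vertex algebra $\C$. Write $o(v)=v_{\wt v-1}$, extended linearly. We claim that
\begin{equation}\label{etrace}
{\rm tr}_{M_n}\,o(v)=\varepsilon(v)\dim M_n\quad\mbox{ for }v\in A
\end{equation}
and for every graded $A$-subquotient $M$ of $V$.

On the lowest weight subspace of $M$, the map $e\mapsto e_{-1}$ is a representation of $V_0$. The common kernel of the $e_{-1}$ with $e\in\mathfrak n$ is therefore nonzero. It is stable under $u_0$, so by Lemma \ref{lnil} it contains some $w\ne0$ with $u_0w=0$. Put $M'=U(\mathfrak l)w$ and $M''=\mathfrak lM'$. By the P-B-W theorem $M'/M''$ is one-dimensional, and $A$ acts on it through $\varepsilon$. Induction on $\dim\bigoplus_{j\le n}M_j$, applied to $M''$ and $M/M'$, proves (\ref{etrace}).

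We now use Zhu's theory \cite{zhu}. The operators $Y[v,z]=Y(e^{zL(0)}v,e^z-1)$ define a vertex operator algebra isomorphic to $V$, graded by $L[0]=L(0)+\frac12L(1)+\cdots$. Let $\mathcal M=\C[E_4,E_6]$ be the ring of modular forms. Let $O\subset\mathcal M\otimes V$ be the submodule generated by all
$$a[0]b\quad\mbox{ and }\quad a[-2]b+\sum_{k\ge2}(2k-1)E_{2k}\,a[2k-2]b,$$
where the $E_{2k}$ are the suitably normalized Eisenstein series. The $\mathcal M$-linear map $v\mapsto{\rm tr}_V\,o(v)q^{L(0)}$ vanishes on $O$. The $\mathcal M$-module $(\mathcal M\otimes V)/O$ is graded by $L[0]$-weight plus modular weight, and modulo $(E_4,E_6)$ it is $R/\{R,R\}$. Hence it is finitely generated (cf. \cite{ak}).

The vector $\tilde u=u+\frac12L(1)u\in A$ has $L[0]$-weight one. So $v^n=\tilde u[-1]^n\one\in A$ has $L[0]$-weight $n$, and $\varepsilon(v^n)=c^n$ with $c=\frac12\varepsilon(L(1)u)$. As $\mathcal M$ is Noetherian, for some $n\ge1$ we have $v^n\equiv\sum_{i=1}^ng_iv^{n-i}$ modulo $O$, where $g_i$ is a modular form of weight $i$. Taking traces and using (\ref{etrace}), we get $c^n=\sum_{i=1}^n c^{n-i}g_i$. Nonzero modular forms of different weights are linearly independent, so $c=0$.
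\end{proof}

If $V$ is quasi-lisse, then $R/\{R,R\}$ is finite-dimensional by a theorem of Etingof and Schedler (\cite{es}, see \cite{ak}). The following theorem therefore applies to $V$.

\begin{thm}\label{tshift}
Let $V$ be a simple $\N$-graded vertex operator algebra such that $R/\{R,R\}$ is finite-dimensional. Then there exist $h\in V_1$ and $e\in\mathfrak n$ such that
$$\omega'=\omega+\D h-\D^2e$$
is a conformal vector making $V$ a $\frac12\N$-graded vertex operator algebra of strong CFT type. We have $L'(0)=L(0)-h_0$ and $L'(0)h=h$.
\end{thm}

\begin{proof}
By Proposition \ref{ptrace} there is $h\in V_1$ with $\varepsilon(L(1)v)=2\langle h,v\rangle$ for all $v\in V_1$. Let $V^c$ be the generalized eigenspaces of $h_0$, with $h\in V^0$. Write the component of $\omega$ in $V^0$ as $\omega-\D^2e$ with $e\in\mathfrak n$, and set $t=\omega+\D h-\D^2e\in V^0_2$. Then
$$t_0=\D,\qquad t_1=L(0)-h_0,\qquad\varepsilon t_2=0,$$
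the last by (\ref{eV0}). The commutator formula for $[t_2,Y(a,x)]$ gives
\begin{equation}\label{emob}
B((m-n-2h_0)a,b)+B(t_2a,b)+B(a,t_2b)=0\quad\mbox{ for }a\in V_m,\ b\in V_n.
\end{equation}
Write $t_1=H-N$, where $H=m-c$ on $V^c_m$ and $N$ is the nilpotent part of $h_0$.

Apply Lemma \ref{lmin} with $P=t_2$ to the lowest weight subspace $V^c_m$ of a nonzero $V^c$. It gives $m-2c\in\N$, and the same then holds for every nonzero $V^c_m$. Thus $H=\frac12(m+(m-2c))$ takes values in $\frac12\N$ and has finite-dimensional eigenspaces, and $\ker H=V^0_0$. If $U=\mathfrak n\cap V^0$ were nonzero, the lemma would give $B(U,V_0)\ne0$, which is false. So $\ker H=\C\one$. By (\ref{eskew}) we now have $h_0t\in\D^2V^0_0=0$, so the derivation $N$ commutes with all $t_n$.

Let $V_{(\Delta)}$ be the eigenspaces of $H$. Since $\varepsilon t_2=0$, we have $t_2V_{(1)}=0$. From $t_2\D=\D t_2+2t_1$ and induction, all eigenvalues of $t_2\D$ on $V_{(\Delta)}$ are positive when $\Delta>0$. Hence
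\begin{equation}\label{edec}
V_{(\Delta)}=(V_{(\Delta)}\cap\ker t_2)\oplus\D V_{(\Delta-1)},
\end{equation}
compatibly with the decomposition into the $V^c$.

Suppose that $N\ne0$. Choose $U=NV^c_m\ne0$ with $\Delta=m-c$ minimal. Then $t_2U=0$, so by Lemma \ref{lmin} we have $B(U,V_n)\ne0$ for $n=m-2c$. Since $\varepsilon h_0=0$, the form $B$ pairs $V^c$ only with $V^{-c}$, and $N$ is skew for $B$. So $B(Na,b)\ne0$ for some $a\in V^c_m$ and $b\in V^{-c}_n$, both of which lie in $V_{(\Delta)}$. As $N$ kills $\D V_{(\Delta-1)}$, by (\ref{edec}) we may assume $t_2a=t_2b=0$. Now (\ref{emob}) reads $-2B(Na,b)=0$, a contradiction. Thus $t_1=H$.

Finally, $t_1t=2t$, $t_3t\in\C\one$, and $t_nt=0$ for $n\ge4$. Skew symmetry gives $\D t_2t=0$, and applying $t_2$ gives $t_2t=0$. So $\omega'=t$ is a conformal vector with the stated properties.
\end{proof}

\begin{rem}
The theorem applies to every simple $\N$-graded $C_2$-cofinite vertex operator algebra, rational or not. Some finiteness condition is needed. The twisted Heisenberg--Virasoro vertex operator algebra at level zero with $c_{LI}\ne0$ is simple \cite{bil}. It has $V_0=\C\one$ and $V_1=\C I$, with $I_0=0$, $\langle I,I\rangle=0$ and $L(1)I\ne0$. No shift changes $L(1)I$.
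\end{rem}

\section{Splitting off a Heisenberg factor}
In this section and the next, $V$ is a $\frac12\N$-graded quasi-lisse vertex operator algebra with $V_0=\C\one$, and $X=X_V$. Such a $V$ has finitely many strong generators. By \cite{bg}, the leaves of $X$ are smooth locally closed subvarieties, and the closure of a leaf is a union of leaves. Each irreducible component $X_1$ contains a dense leaf $X_1^\circ$, which meets no other component.

A {\em monomial} is a vector $y^1_{-n_1-1}\cdots y^l_{-n_l-1}\one$ with all $n_i\ge0$, and its {\em order} is $\sum n_i$. For real $j$, let $F^j$ be the span of the monomials of order at least $j$. By \cite{li-ab}, for $a\in F^i$ and $b\in F^j$ we have $a_nb\in F^{i+j-n-1}$, and $a_nb\in F^{i+j-n}$ if $n\ge0$. Moreover $\gr V$ is a commutative differential algebra generated by $R=V/F^1$. We write $\bar a$ for the image of $a$ in $R$. Give the mode $a_n$ with $a\in F^i$ the degree $i-n-1$, and let $\U^d$ be the span of the products of modes of total degree at least $d$. The commutator formula gives
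\begin{equation}\label{eU}
[\U^d,\U^{d'}]\subset\U^{d+d'+1}.
\end{equation}

\begin{lem}\label{lfil}
Let $W$ be a vertex algebra spanned by a family of vectors $y$ with degrees $d(y)\ge0$ in a discrete subgroup of $\Q$. Assume that for $n\ge0$ each $y_ny'$ is a linear combination of vectors $\D^ky''$ with
$$d(y'')+k\ge d(y)+d(y')-n-1.$$
Let $G^s$ be the span of the monomials in the $y$ with $\sum(d(y^i)+n_i)\ge s$. Then $a_nb\in G^{s+s'-n-1}$ for $a\in G^s$ and $b\in G^{s'}$. If the inequalities can be taken strict, the associated graded algebra is commutative.
\end{lem}

\begin{proof}
Give $y_n$ the degree $d(y)-n-1$. A commutator of two such modes is a combination of modes whose degree is at least the sum of the two degrees, and greater in the strict case. Moving nonnegative modes to the right shows that $y_n$ raises the filtration by at least its degree. The iterate formula gives the general case.
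\end{proof}

Fix a point $p\in X$ with maximal ideal $\m\subset R$, lying on a leaf $S$ of dimension $2m$. Let $\mathfrak M\subset V$ be the preimage of $\m$. Apply Lemma \ref{lfil} with $d(\one)=0$ and $d=\frac12$ on $\mathfrak M$, and call the resulting filtration $I^s$. The associated graded vertex algebra $A$ is strongly generated by $A_{1/2}$, a quotient of $\m/\m^2$. So each $V/I^s$ is finite-dimensional. Set $\hat V=\varprojlim V/I^s$.

All products extend continuously to $\hat V$. The sums in the commutator, iterate and skew symmetry formulas converge, so these formulas remain valid there. A hat denotes closure in $\hat V$. The image of $I^{k/2}$ in $R$ is $\m^k$, so $\hat V/\hat F^1$ is the completion $\hat R$ of $R$ at $p$.

\begin{lem}\label{lkrull}
Let $j\in\N$ and $v\in V\cap\hat F^j$. There are $s^1,\dots,s^j\in V\setminus\mathfrak M$ with $s^1_{-1}\cdots s^j_{-1}v\in F^j$.
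\end{lem}

\begin{proof}
It suffices to show that if $v\in F^i\cap\hat F^{i+1}$, then the class of $v$ in $F^i/F^{i+1}$ is killed by an element of $R\setminus\m$. Choose finitely many $x\in\mathfrak M$ whose images generate $R$. By (\ref{eU}), the operators $x_{-1}$ on $M=V/F^{i+1}$ generate a finite-dimensional nilpotent Lie algebra, and $M$ is finitely generated over its enveloping algebra. Let $J$ be the augmentation ideal, and put $M_k=\sum_lJ^{k-2l}F^l\subset M$, where $J^k=(1)$ for $k\le0$.

Suppose $\Phi\in\U^0$ maps each $F^l$ into $F^{l+1}$. Its $h$-fold commutators with the $x_{-1}$ map $F^l$ into $F^{l+\max(1,h)}$, so $\Phi M_k\subset M_{k+1}$. For $a\in\mathfrak M$ and $n\ge0$, the operator $a_{-n-1}$ differs from an element of $J$ by such a $\Phi$. Hence a monomial with $k$ factors from $\mathfrak M$ lies in $M_k\subset J^{k-2i}M$. It follows that $v\in J^kM$ for all $k$.

Ideals in the enveloping algebra of a nilpotent Lie algebra have the Artin--Rees property (\cite{mr}, Section 4.2). So the class of $v$ lies in $\bigcap_k\m^k(F^i/F^{i+1})$, and Krull's intersection theorem finishes the proof.
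\end{proof}

\begin{prop}\label{pdarboux}
There are $\beta^1,\dots,\beta^{2m}\in\hat{\mathfrak M}$ with $\beta^i_n\beta^j=\delta_{n,0}J_{ij}\one$ for $n\ge0$, where $(J_{ij})$ is the standard symplectic matrix.
\end{prop}

\begin{proof}
Choose $x^i\in\mathfrak M$ with $\{\bar x^i,\bar x^j\}(p)=J_{ij}$. On $A$ their modes form a Heisenberg algebra of level one, whose annihilation operators are locally nilpotent. By complete reducibility (\cite{lw}, Theorem 2.7), $A=\C[x^i_{-n-1}]\otimes A'$, and the $x^i_n$ with $n\ge0$ act as partial derivatives.

Put $e^{ij}_n=x^i_nx^j-\delta_{n,0}J_{ij}\one$. Assume that $e^{ij}_n\in I^{s-n}$ for all $n\ge0$, which holds for $s=\frac12$. We shall find $y^i\in I^{s+1/2}$ such that the vectors $x^i-y^i$ satisfy the same condition with $s+\frac12$ in place of $s$. Passing to the limit then proves the proposition.

Let $e^{ij}(\lambda)=\sum_n e^{ij}_n\lambda^n/n!\in A[\lambda]$ denote the leading terms, and put $x^i_\lambda=\sum_{n\ge0}x^i_n\lambda^n/n!$. Let $C^q$ be the space of families $c^{i_1\cdots i_q}(\lambda_1,\dots,\lambda_q)\in A[\lambda_1,\dots,\lambda_q]$ that are skew under simultaneous permutation of indices and variables. The operators $x^i_\lambda$ define the Chevalley--Eilenberg differential $d$ on $C^\bullet$. This is the polynomial de Rham complex of $\C[x^i_{-n-1}]$ tensored with $A'$, so it is exact in positive degrees. The operator $\delta=\D+\sum\lambda_a$ commutes with $d$ and is injective in positive degrees.

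Set $c^{ij}(\lambda,\mu)=\frac12(e^{ij}(\lambda)-e^{ji}(\mu))$. Skew symmetry says that $c^{ij}\equiv e^{ij}(\lambda)$ modulo the image of $\delta$. The commutator formula says that $dc=\delta b$ for some $b\in C^3$. Then $db=0$, so $b=da$, and $c-\delta a=dz$ for some $z\in C^1$. Putting $y^i=z^i(-\D)\in A$, we obtain
$$e^{ij}(\lambda)=x^i_\lambda y^j-x^j_{-\lambda-\D}y^i=x^i_\lambda y^j+y^i_\lambda x^j.$$
We may take $y^i$ homogeneous of degree $s+\frac12$ and lift it to $I^{s+1/2}$. Since $y^i_ny^j\in I^{2s-n}$, the lifts have the required property.
\end{proof}

Let $\Omega\subset\hat V$ be the common kernel of the $\beta^i_n$ with $n\ge0$. It is a closed subalgebra. Arrange the modes of the $\beta^i$ into creation operators ${\bf q}_\alpha$ and annihilation operators ${\bf p}_\alpha$ with $[{\bf p}_\alpha,{\bf q}_{\alpha'}]=\delta_{\alpha\alpha'}$. In multi-index notation the series
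$$\Pi=\sum_\mu\frac{(-1)^{|\mu|}}{\mu!}{\bf q}^\mu{\bf p}^\mu,\qquad v=\sum_\mu\frac1{\mu!}{\bf q}^\mu\Pi({\bf p}^\mu v)$$
converge, and they identify $\hat V$ with $\Omega[[{\bf q}]]$. The operator $\Pi$ is the projection onto $\Omega$ along the closed span of the ${\bf q}_\alpha\hat V$. It preserves $\hat F^j$ and $\hat I^s$, and it commutes with $\D$ and with the modes of $\Omega$. By skew symmetry,
\begin{equation}\label{ePi}
\Pi(a_nv)=(\Pi a)_nv\quad\mbox{ for }a\in\hat V,\ v\in\Omega.
\end{equation}
Put $F^j\Omega=\Omega\cap\hat F^j$ and $Z=\Omega/F^1\Omega$. Then $\hat R=Z[[\bar\beta^1,\dots,\bar\beta^{2m}]]$, and $Z$ is the Poisson commutant of the $\bar\beta^i$. Let $\m_Z$ be its maximal ideal.

\begin{thm}\label{tsplit}
(a) The ideal of $Z$ generated by $\{Z,Z\}$ has radical $\m_Z$, and $\m_Z\hat R$ is the ideal of $S$ at $p$.

(b) There is a grading $\Omega=\prod_{h\in\Q}\Omega_h$, compatible with the $F^j\Omega$, in which $\wt(a_nb)=\wt a+\wt b-n-1$. There is $t\in\Omega_2$ with $t_0=\D$ on $\Omega$ and $t\equiv\omega$ modulo $\hat F^1$.

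(c) There are finitely many homogeneous $z^i\in\Omega$ whose images generate $\m_Z$. The space $F^j\Omega$ is the closed span of the ordered monomials in the $z^i$ of order at least $j$.
\end{thm}

\begin{proof}
Near $p$, the leaf $S$ is the locus where the Poisson matrix has rank $2m$. In $\hat R$ the minors of size $2m+1$ generate the same ideal as $\{Z,Z\}$. Since $\dim S=2m$, this gives (a).

By (\ref{ePi}) we have $(\Pi\omega)_0=\D$ on $\Omega$. So $L=(\Pi\omega)_1$ satisfies $[L,a_n]=(La)_n-(n+1)a_n$. It induces a derivation $\xi$ of $Z$ with
\begin{equation}\label{exi}
\xi\{a,b\}=\{\xi a,b\}+\{a,\xi b\}-\{a,b\}.
\end{equation}
Hence $\xi$ preserves the ideal generated by $\{Z,Z\}$, and therefore its radical $\m_Z$. Now $\hat I^s$ is the closed span of monomials in the $\beta^i$ and in elements of $\Omega\cap\hat{\mathfrak M}$, with the $\beta^i$ on the left. Applying $\Pi$, we see that $L$ preserves each $\Omega\cap\hat I^s$. So $\Omega$ is the product of the generalized eigenspaces of $L$. Applying to the eigenvalues a $\Q$-linear map $\C\to\Q$ that fixes $1$ gives the grading.

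The element $\bar\omega$ is Poisson central, so $\Pi\omega\equiv\omega$ modulo $\hat F^1$. Therefore $L\Pi\omega=\Pi L(0)\Pi\omega\equiv2\Pi\omega$. The component $t$ of $\Pi\omega$ of weight $2$ has the properties in (b). For (c), note that $\hat F^j$ is the closed span of the ordered monomials of order at least $j$ in the $\beta^i$ and $z^i$, and apply $\Pi$.
\end{proof}

\section{Regularity of the symplectic form}
In this section we use the vector $t$ to show that the symplectic form of each component of $X$ extends to a resolution. We keep the notation of Section 3, and we let $\Delta\ge1$ be an upper bound for the weights of the $z^i$. We shall use the standard fact that in a commutative differential $\Q$-algebra, if $ab$ is nilpotent, then so is every $\partial^na\cdot\partial^kb$.

\begin{prop}\label{pslope}
For every $p\in X$ and $\sigma<1$ there is a constant $C$ such that $t_{-1}^K\one\in F^{\sigma K-C}\Omega$ for all $K\ge0$.
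\end{prop}

\begin{proof}
We use descending induction on $\dim S$. Fix a rational $\sigma\in(0,1)$. Apply Lemma \ref{lfil} to $V[\tau]$, with $\tau$ a central constant, giving every $\tau^av$ degree $0$ and also giving $\tau\omega$ degree $\sigma$. The inequalities are strict because $\omega_0\omega=\D\omega$.

Let $G^s_a\subset V$ be the coefficient of $\tau^a$ in $G^s$. It is spanned by the monomials of order $j$ with $b\le a$ marked factors $\omega$, where $\sigma b+j\ge s$. Then $\mathcal G=\bigoplus G^s_a/G^{>s}_a$ is a commutative differential algebra containing $\gr V$. Let $T$ be the class of $\omega\in G^\sigma_1$. Taking closures at $p$ gives a similar algebra $\hat{\mathcal G}$, in which $T$ is also the class of $t$. Let $\mathfrak a\subset R$ be the ideal of elements that kill some power of $T$ in $\mathcal G$.

Suppose the proposition holds at a point $p'$, and work at $p'$. We have $\omega_{-1}=t_{-1}+v_{-1}$ with $v\in\hat F^1$. By (\ref{eU}), $\omega_{-1}^K\one$ is a sum of terms $\Phi_i\,t_{-1}^{K-i}\one$ with $\Phi_i$ of degree at least $i$. Using the proposition for some $\sigma'\in(\sigma,1)$, we get $\omega_{-1}^K\one\in\hat F^j$ with $j>\sigma K$ for large $K$. By Lemma \ref{lkrull}, $\mathfrak a$ does not vanish at $p'$.

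All points near $p$ outside $S$ lie on leaves of larger dimension. So by induction the zero set of $\mathfrak a$ near $p$ lies in $S$. By Theorem \ref{tsplit}(a), each $\bar z^iT$ is nilpotent in $\hat{\mathcal G}$. Fix $\epsilon>0$, put $\nu=\max(2\Delta,2/\epsilon)$, and choose $M$ with
\begin{equation}\label{enilp}
(\partial^n\bar z^i\cdot\partial^kT)^M=0\quad\mbox{ for all }i\mbox{ and all }n,k\le\nu.
\end{equation}

Say that a monomial has {\em type} $(b,j)$ if it has order $j$ and consists of $b$ factors $t$ followed by factors $z^i$. As in Theorem \ref{tsplit}(c), $\Omega\cap\hat G^s_a$ is the closed span of the monomials of types $(b,j)$ with $b\le a$ and $\sigma b+j\ge s$.

Consider a monomial of weight $2K$ and type $(b,j)$ with $b\ge\epsilon K$ and $j\le K-b$. The weights of its factors $z^i$ add up to $2K-2b-j\ge K-b$, so there are at least $(K-b)/\Delta$ such factors. At least half of them, and at least half of the factors $t$, have order at most $\nu$. So there is $N\ge1$, independent of $K$, such that if $K$ is large and $K-b\ge N$, then the monomial has $M$ equal factors of each of these two kinds. By (\ref{enilp}) it then lies in $\hat G_b^{>\sigma b+j}$.

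Let $K$ be large and put $j_0=\sigma(K-N)-\epsilon K$. We claim that every monomial of weight $2K$ and type $(b,j)$ with $b\le K-N$ and $\sigma b+j\ge\sigma(K-N)$ lies in $F^{j_0}\Omega$. We use induction on $b$, and for fixed $b$ descending induction on $j$. We may assume $j<j_0$, and then $b>\epsilon K$. If $j\le K-b$, the monomial lies in $\hat G_b^{>\sigma b+j}$ and the induction hypothesis applies. If $j>K-b$, we unmark one factor $t$. The monomial lies in $\hat G_{b-1}^{\sigma(b-1)+j}\subset\hat G_{b-1}^{\sigma(K-1)}$, and the induction hypothesis applies again.

Since $t_{-1}^K\one\in\hat G_{K-N}^{\sigma(K-N)}$, we conclude that $t_{-1}^K\one\in F^{(\sigma-\epsilon)K-N}\Omega$ for large $K$. As $\sigma$ and $\epsilon$ are arbitrary, the proof is complete.
\end{proof}

\begin{prop}\label{ppos}
Let $Q\ne\m_Z$ be a minimal prime of $Z$. Then $\bar z^i\notin Q$ for some $z^i$ of positive weight.
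\end{prop}

\begin{proof}
Suppose not. Choose $s\in\Omega$ with $\bar s\notin Q$ such that $\bar s\bar z^i$ is nilpotent for all $z^i$ of positive weight. Choose $M$ with $(\bar s\,\partial^n\bar z^i)^M=0$ in $\gr\Omega$ for these $i$ and all $n\le2\Delta$. Let $N^j$ be the set of $v\in\Omega$ with $s_{-1}^kv\in F^j\Omega$ for some $k$. The image of $N^1$ in $Z$ lies in $Q$.

Let $\Phi$ be a product of modes with $\Phi F^j\Omega\subset N^{j+d}$ for all $j$. Then $\Phi N^j\subset N^{j+d}$. Indeed, in
$$s_{-1}^k\Phi v=\sum_h\binom kh(\ad s_{-1})^h(\Phi)\,s_{-1}^{k-h}v$$
the terms with $h$ large lie in $F^{j+d}\Omega$ by (\ref{eU}), and the others lie in $N^{j+d}$ once $k$ is large. In particular $z^i_{-n-1}$ raises the $N$-filtration by $n$, and $f_1$ lowers it by at most $1$ for any $f\in\Omega$. If $\wt z^i>0$ and $n\le2\Delta$, then $(z^i_{-n-1})^M$ raises it by $nM+1$.

An ordered monomial in the $z^i$ of weight $2K$ and order $j\le K$ has at least $K/\Delta$ factors of positive weight, and at least half of these have order at most $2\Delta$. So it lies in $N^{j+cK-C'}$, where $c=1/(2\Delta M)$ and $C'$ is a constant. Take $\sigma>1-c$ in Proposition \ref{pslope}. For large $K$, the vector $t_{-1}^K\one$ then lies in the closure of $N^{K+1}$. Hence the image of $f_1^Kt_{-1}^K\one$ in $Z$ lies in $Q$ for every $f\in\Omega$.

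We compute this image in another way. Proposition \ref{pslope} shows that $\bar t$ is nilpotent, so $\bar t\in Q$. Therefore $f_1^Kt_{-1}^K\one$ is congruent modulo $Q$ to
$$(-\ad t_{-1})^K(f_1^K)\one=\sum_{k_1+\cdots+k_K=K}\frac{K!}{k_1!\cdots k_K!}\prod_l(-\ad t_{-1})^{k_l}(f_1)\,\one.$$
Since $t_0=\D$, the commutator $[t_{-1},a_n]$ is a sum of modes $b_{n'}$ with $n'\le n-2$. So the $l$-th factor raises the $F$-filtration by at least $2k_l-2$ if $k_l\ge1$, and by at least $-1$ if $k_l=0$. Every term in which some $k_l$ vanishes thus lies in $F^1\Omega$. Also $[f_1,t_{-1}]$ acts on $Z$ as multiplication by the image of $t_1f$.

Let $\xi$ now denote the derivation of $Z$ induced by $t_1$. We have shown that $K!(\xi\bar f)^K\in Q$, so $\xi Z\subset Q$. Formula (\ref{exi}) holds for this $\xi$, and minimal primes are Poisson ideals. Hence $\{Z,Z\}\subset Q$, contrary to Theorem \ref{tsplit}(a).
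\end{proof}

\begin{prop}\label{preg}
Let $X_1$ be a component of $X$, and let $\varpi$ be the symplectic form of $X_1^\circ$. Then $\varpi$ extends to a regular form on a resolution $\tilde X\to X_1$.
\end{prop}

\begin{proof}
Suppose not. Among the polar divisors of $\varpi$ choose one, $E$, whose generic point maps to a leaf $S$ of largest dimension. Then $S\ne X_1^\circ$, and $\varpi$ is regular over all leaves of larger dimension. A general point of $E$, lying over $p\in S$, gives a homomorphism $\varphi:\hat R\to\C[[w_1,\dots,w_{d-1},\zeta]]$, where $d=\dim X_1$ and $E=\{\zeta=0\}$. It has Jacobian rank $d$, so its kernel is a minimal prime $Q[[\bar\beta]]$, with $Q\ne\m_Z$. Moreover $\varphi(\m_Z)\subset(\zeta)$.

Let $\varphi_0$ agree with $\varphi$ on $Z$ and send the $\bar\beta^i$ to $0$. By Proposition \ref{ppos},
$$r=\min\{{\rm ord}_\zeta\,\varphi(\bar z^i)/\wt z^i\;|\;\wt z^i>0\}$$
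is a positive rational number. Let $\eta$ be a new variable and put $\lambda=\eta\zeta^{-r}$. For a suitable integer $e$, and with $k$ the fraction field of $\C[[w]]$, define
$$\varphi_1:\hat R\to\mathcal O=k((\eta^{1/e}))[[\zeta^{1/e}]],\qquad\bar\beta^i\mapsto0,\quad\bar z^i\mapsto\lambda^{\wt z^i}\varphi(\bar z^i).$$
Power series converge under this substitution, because each image has positive $\zeta$-order or else has $\zeta$-order zero and positive $\eta$-order. The relations of $Z$ and the ideal $Q$ are homogeneous. So $\varphi_1$ is well defined and kills $Q$.

For $\psi=\varphi,\varphi_0,\varphi_1$, let $P_\psi$ be the image under $\psi$ of the Poisson matrix of the coordinates $\bar\beta^i,\bar z^i$. It is block diagonal, and it has rank $d$ in all three cases. So each $\psi$ sends the generic point into $X_1^\circ$. If $\delta_1,\delta_2$ are continuous derivations of the target, the vector obtained by applying $\delta_a\psi$ to the coordinates has the form $P_\psi c_a$, and $\psi^*\varpi(\delta_1,\delta_2)=\pm c_1^tP_\psi c_2$. In particular $\varphi^*\varpi-\varphi_0^*\varpi$ is regular.

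Take $\delta_1,\delta_2$ among the $\partial/\partial w_i$ and $\zeta\partial/\partial\zeta+r\eta\partial/\partial\eta$. These preserve $\mathcal O$ and kill $\lambda$. Since the Poisson bracket of $Z$ has weight $-1$, we get
$$\varphi_1^*\varpi(\delta_1,\delta_2)=\lambda\,\varphi_0^*\varpi(\delta_1,\delta_2).$$
Some $\varphi_1(\bar z^i)$ is a unit of $\mathcal O$. So $\varphi_1$ sends the closed point to a point of $X_1\setminus\bar S$ that specializes to $p$, and this point lies on a leaf of larger dimension. Lifting $\varphi_1$ to $\tilde X$, we find that the left side lies in $\mathcal O$. Hence $\varphi_0^*\varpi(\delta_1,\delta_2)$ has positive $\zeta$-order. This means that $\varphi_0^*\varpi$, and so $\varphi^*\varpi$, has no pole along $E$, a contradiction.
\end{proof}

Let $\Eu$ be the Euler vector field of the grading of $R$, and set $\theta=\iota_\Eu\varpi$. Then $\theta$ has weight one, $\theta(\Eu)=0$ and $d\theta=\varpi$.

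\begin{coro}\label{ctheta}
The pullback of $\theta$ under any morphism from a smooth irreducible variety to $X_1$ whose image meets $X_1^\circ$ is regular.
\end{coro}

\begin{proof}
The form $\theta$ is regular on an equivariant resolution, and the morphism lifts to this resolution in codimension one.
\end{proof}

\section{Irreducibility of the associated variety}
In this section we pair two joint eigenvectors attached to different components of $X$, and we show that the pairing must vanish, which is absurd. Until Theorem \ref{tmain}, $V$ is simple, quasi-lisse and of strong CFT type, and we assume that $X$ has two different components $X_1,X_2$. Let $R_1,R_2$ be their coordinate rings. Fix homogeneous strong generators $a^i$ of weights $\Delta_i$.

First, we need a fact about curves. Call a morphism $\gamma:\mathbb A^1\to X$ a {\em line} if each $\bar a^i\circ\gamma$ has degree at most $\Delta_i$.

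\begin{lem}\label{lline}
There is a homogeneous $f\in R$, nonzero on $X_1$ and vanishing on $X\setminus X_1^\circ$, with the following property. If $\gamma$ is a line with $f(\gamma(0))\ne0$, then $\theta(\gamma'(0))=0$, and $\gamma'(0)=0$ only if $\gamma$ is constant.
\end{lem}

\begin{proof}
Let $\Gamma$ be a smooth irreducible family of lines with $\gamma(0)\in X_1^\circ$, and let $\Psi:\Gamma\times\mathbb A^1\to X_1$ be the evaluation map. By Corollary \ref{ctheta}, $\Psi^*\theta=\alpha\,dz+\beta$, where the function $\alpha$ and the form $\beta$ on $\Gamma$ are polynomial in $z$. Acting on $\Psi$ by $z^{-1}$ through the grading gives a map that is regular at infinity in the coordinate $z^{-1/2}$. So $z^{-1}\Psi^*\theta$ is regular there. Hence $\alpha=0$, which is the first assertion, and $\beta=\beta_0+z\beta_1$. It follows that $\iota_{\partial_z}\Psi^*\varpi=\beta_1$ is independent of $z$.

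Suppose that $\gamma'(0)=0$ throughout $\Gamma$ and that $\gamma\mapsto\gamma(0)$ is dominant. Then $\beta_1=0$. For general $\gamma$, the variations of $\gamma(z)$ in $\Gamma$ span the tangent space at $z=0$, hence for general $z$. So $\gamma'=0$. Therefore the initial points of the nonconstant lines with $\gamma'(0)=0$ form a conic constructible set that is not dense in $X_1$, and we choose $f$ to vanish on it.
\end{proof}

Let $g\in R$ be a corresponding element for $X_2$. Then $fg$ vanishes on $X$.

\begin{lem}\label{lnorm}
There are Hilbert norms on the spaces $(R_1)_n$ such that, uniformly in $n$, multiplication by any fixed homogeneous element is bounded, multiplication by $f$ is bounded below, and each $\{\bar a^i,\cdot\}$ has norm $O(n+1)$. The same holds for $R_2$ and $g$.
\end{lem}

\begin{proof}
Choose a homogeneous Noether normalization $\C[y]\subset R_1$, and a homogeneous basis of the fraction field over $\C(y)$ whose $\C[y]$-span contains $R_1$. The elements of $(R_1)_n$ become vectors of polynomials of degree $O(n+1)$. Multiplication by the $\bar a^i$ and by $f^{-1}$ is given by matrices of rational functions, and the $\{\bar a^i,\cdot\}$ by first order operators with rational coefficients. Choose a torus $|y_j|=\rho_j$ on which one monomial of a common denominator dominates, and take the $L^2$ norm on this torus.
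\end{proof}

For $b\in V_\Delta$ write $b(k)=b_{k+\Delta-1}$. Since $V$ is simple and of strong CFT type, it has a nondegenerate invariant bilinear form (\cite{li-form}; the argument is the same for half-integer weights). The adjoint of $b(k)$ is $e^{\pi i\Delta}\sum_j(L(1)^jb)(-k)/j!$. Define $w\in\prod_nV_n\otimes(R_1)_n$ by $(w,v)=e^{-\pi i\,\wt v}\bar v$, and let $\phi:V\to R_2$ be the natural map. Then $b(k)w=0$ for $k>\Delta$, $\phi\,b(k)=0$ for $k<-\Delta$, and
\begin{equation}\label{ewhit}
\begin{array}{ll}
b(\Delta)w=\bar bw,\qquad&b(\Delta-1)w=-(\{\bar b,\cdot\}+\overline{L(1)b})w,\\[2pt]
\phi\,b(-\Delta)=\bar b\phi,&\phi\,b(1-\Delta)=\{\bar b,\cdot\}\phi.
\end{array}
\end{equation}

A {\em word} is a product $u=b^1(k_1)\cdots b^l(k_l)$. Put $W(u)=\sum\wt b^j$ and $k(u)=\sum k_j$, and set
$$\langle u\rangle=\phi(uw)\in\prod_{n,n'}(R_1)_n\otimes(R_2)_{n'}.$$
The constant term of $\langle1\rangle$ is nonzero.

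Fix an ordering of the modes $a^i(k)$ with $|k|\le\Delta_i$ in which those with $k=-\Delta_i$ come first, then the other negative modes, the zero modes, the other positive modes, and last those with $k=\Delta_i$. An ordered word in these modes is {\em standard}. It is {\em reduced} if it contains no $a^i(\pm\Delta_i)$. For a standard $u$ let $\kappa(u)$ be the sum of its positive $k_j$, and put
$$e(u)=\sum(\wt b^j-|k_j|)=W(u)+k(u)-2\kappa(u)\in\N.$$
There are finitely many reduced words with a given $e(u)$. With the value of $k(u)$ understood, let $\mathcal C(W,\kappa)$ be the finite-dimensional span of the $\langle u\rangle$ for standard $u$ with $W(u)\le W$ and $\kappa(u)\ge\kappa$.

Let $\mathcal O$ be the polynomial ring in the symbols $a^i(k)$, $|k|\le\Delta_i$, modulo the conditions that the series $\sum_ka^i(k)z^{-k}$ satisfy the relations of $R$. Define $\mathcal O^+$ in the same way using $0\le k\le\Delta_i$, with the further condition that $(a^i(\Delta_i))$ lies in $X_1$. Define $\mathcal O^-$ using $-\Delta_i\le k\le0$ and $X_2$. The points of $\mathcal O^+$ and $\mathcal O^-$ are the lines starting in $X_1$ and in $X_2$. A word in the $a^i(k)$ has an image in each of these rings, modes outside the relevant range being sent to zero.

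\begin{lem}\label{lwords}
(a) If $u=u'u''$ with $W(u)\le W$ and $k(u'')\ge\kappa$, then $\langle u\rangle\in\mathcal C(W,\kappa)$.

(b) Let $u$ be a combination of words in the $a^i(k)$ with the same $W$ and $k$. If its image in $\mathcal O$ is zero, then $\langle u\rangle\in\mathcal C(W-\frac12,0)$.

(c) Let $u=u'u''$ be such a combination, with $k(u'')=\kappa$. Suppose that $u'$ is a word in negative modes and $u''$ is zero in $\mathcal O^+$, or that $u''$ is a word in positive modes and $u'$ is zero in $\mathcal O^-$. Then
$$\langle u\rangle\in\mathcal C(W-\tfrac12,\kappa)+\mathcal C(W,\kappa+\tfrac12).$$
\end{lem}

\begin{proof}
A commutator of two modes lowers $W$ by at least one. A mode of a monomial in the $a^i$ is a sum of words in the $a^i(k)$, and $W$ drops by the order of the monomial. These sums are finite on each weight space. They cause no difficulty, since finite-dimensional spaces are closed under componentwise limits.

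For (a) use induction on $W$. Modulo terms covered by the induction hypothesis, we may expand $u'$ and $u''$ in the $a^i(k)$ and move the positive modes of $u''$ to the right end. We may then reorder the remaining modes, and finally reorder all the positive modes. A mode with $|k|>\Delta_i$ can be moved to an end of the word, where it gives zero. What remains is standard with $\kappa(u)\ge\kappa$.

The normally ordered form of a homogeneous relation of $R$ lies in $C_2(V)$. So each coefficient of the relation, taken in all the modes $a^i(k)$, equals a sum of words with smaller $W$. With (a), this gives (b).

In the first case of (c), by (a) the factors of $u''$ commute modulo $\mathcal C(W-\frac12,\kappa)$, and the relations just described hold modulo the same space. A term of $u''$ containing a negative mode contributes to $\mathcal C(W,\kappa+\frac12)$ once that mode is moved to its left end. Modes with $k>\Delta_i$, and the ideal of $X_1$ evaluated on the $a^i(\Delta_i)$, kill $w$. The second case is symmetric.
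\end{proof}

\begin{prop}\label{pirr}
The associated variety of a simple quasi-lisse vertex operator algebra of strong CFT type is irreducible.
\end{prop}

\begin{proof}
We derive a contradiction from the existence of $X_1\ne X_2$. Give $(R_1)_n\otimes(R_2)_{n'}$ the Hilbert tensor product of the norms of Lemma \ref{lnorm}. For a standard $u$ and $\ell\in\frac12\N$, let $\langle u\rangle_\ell$ be the component of $\langle u\rangle$ of $R_1$-degree $\ell+\kappa(u)$. There are no components of smaller degree. For a parameter $\Lambda\ge1$ set
$$N(u,\ell)=\Lambda^{2\ell}(\Lambda+\ell)^{-e(u)}\|\langle u\rangle_\ell\|.$$
Let $N_e(\ell)$ be the maximum of $N(u,\ell')$ over reduced $u$ with $e(u)\le e$ and over $\ell'\le\ell$. Constants denoted by $C$ may depend on the words involved, but never on $\Lambda$ or $\ell$. By (\ref{ewhit}), $N(u,\ell)\le CN_{e(u)}(\ell)$ for every standard $u$.

Suppose that $\langle u\rangle$ is as in Lemma \ref{lwords}(c), and put $e=W+k-2\kappa$. Its component $\rho$ of $R_1$-degree $\ell+\kappa$ is a fixed combination of terms $\langle v\rangle_{\ell'}$ with $v$ standard, $\ell'\le\ell$, $e(v)<e$ and $2(\ell-\ell')\le e-e(v)$. Hence
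\begin{equation}\label{elow}
\Lambda^{2\ell}(\Lambda+\ell)^{-e}\|\rho\|\le C\frac\Lambda{\Lambda+\ell}N_{e-1}(\ell).
\end{equation}
Write $f^+$ for $f$ evaluated on the $a^i(\Delta_i)$, and $g^-$ for $g$ evaluated on the $a^i(-\Delta_i)$.

{\em Step 1.} The symbols $a^i(\Delta_i-1)$ are the coordinates of $\gamma'(0)$. By Lemma \ref{lline} and the Nullstellensatz there is $e_0$ with the following property. For every standard word $u''$ in nonnegative modes with $e(u'')\ge e_0$, we have
$$u''(f^+)^M=\sum_{\Delta_i\ge1}p_i\,a^i(\Delta_i-1)\quad\mbox{ in }\mathcal O^+$$
for some $M$, where the $p_i$ are homogeneous with $e(p_i)=e(u'')-1$. We choose $e_0$ so that the same holds for $\mathcal O^-$ and $g^-$.

Let $u$ be reduced with $e(u)>2e_0$. One of these two relations applies, to the nonnegative or to the nonpositive part of $u$. In the first case write $u=u'u''$, with $u'$ the negative part. By (\ref{ewhit}), $f^M\langle u\rangle$ is a sum of first order operators applied to the $\langle u'p_i\rangle$, plus a term to which (\ref{elow}) applies. Lemma \ref{lnorm} gives $N(u,\ell)\le CN_{e(u)-1}(\ell)$. The second case is the same. Writing $N_*=N_{2e_0}$, we conclude that $N_e(\ell)\le CN_*(\ell)$ for every $e$.

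{\em Step 2.} Hamiltonian vector fields span the tangent bundle of $X_1^\circ$. So on $R_1$ we have $f^M\Eu=\sum c_i\{\bar a^i,\cdot\}$ for some $M$ and some homogeneous $c_i$ divisible by $f$. Put $\Theta=\sum a^i(\Delta_i-1)c_i^+$, where $c_i^+$ is $c_i$ evaluated on the $a^j(\Delta_j)$. Then $W(\Theta)=k(\Theta)+1$.

At a line $\gamma$ with $f(\gamma(0))\ne0$, the image of $\Theta$ in $\mathcal O^+$ takes the value $\pm f^M\theta(\gamma'(0))=0$. It also vanishes where $f(\gamma(0))=0$. So $\Theta^K=0$ in $\mathcal O^+$ for some $K$, and (\ref{elow}) applies to $u\Theta^K$ with $e=e(u)+K$.

On the other hand, $\langle v\Theta\rangle=-(f^M\Eu+c)\langle v\rangle$ for every word $v$, with a fixed homogeneous $c\in R_1$. For large $\ell$ the $K$-th power of this operator is bounded below by a constant times $\ell^K$. With Step 1 we get
$$\Big(\frac\ell{\Lambda+\ell}\Big)^KN(u,\ell)\le C\frac\Lambda{\Lambda+\ell}N_*(\ell).$$
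Thus there is $C_1$ such that $N(u,\ell)\le\frac12N_*(\ell)$ for all $\ell\ge C_1\Lambda$ and all reduced $u$ with $e(u)\le2e_0$. Consequently $N_\infty=\sup_\ell N_*(\ell)$ is finite, and it is attained at some $\ell\le C_1\Lambda$. It is positive because $\langle1\rangle\ne0$.

{\em Step 3.} A point of $\mathcal O$ is a morphism to $X$ from the punctured line with coordinate $z^{1/2}$. Since $fg$ vanishes on $X$, one of $f,g$ vanishes identically along this curve. The elements $f^+$ and $g^-$ are coefficients of their pullbacks, so $(f^+g^-)^M=0$ in $\mathcal O$ for some $M$.

Let $u$ be reduced with $e(u)\le2e_0$, and apply Lemma \ref{lwords}(b) to $(g^-)^Mu(f^+)^M$. It shows that $(f^M\otimes g^M)\langle u\rangle_\ell$ is a fixed combination of terms $\langle v\rangle_{\ell'}$ with $|\ell-\ell'|\le C$ and
$$2(\ell-\ell')+e(v)-e(u)\le-\tfrac12.$$
For $\ell\le C_1\Lambda$, both $\Lambda+\ell$ and $\Lambda+\ell'$ lie between $\Lambda$ and $C\Lambda$. By Lemma \ref{lnorm} and Step 1 we obtain $N(u,\ell)\le C\Lambda^{-1/2}N_\infty$. Therefore $N_\infty\le C\Lambda^{-1/2}N_\infty$, which is false for large $\Lambda$.
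\end{proof}

Neither simplicity nor the Poisson algebra $R$ depends on the conformal vector. Combining Theorem \ref{tshift} with Proposition \ref{pirr}, we obtain:

\begin{thm}\label{tmain}
Let $V$ be a simple $\N$-graded vertex operator algebra such that $V/C_2(V)$ is finitely generated and $X_V$ has finitely many symplectic leaves. Then $X_V$ is irreducible.
\end{thm}

\begin{thebibliography}{99}
\bibitem{ara} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, {\em Math. Z.} {\bf 270} (2012), 559--575.
\bibitem{ak} T. Arakawa and K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, in {\em Lie Groups, Geometry, and Representation Theory}, Progr. Math. {\bf 326}, 2018, 41--57.
\bibitem{am1} T. Arakawa and A. Moreau, Sheets and associated varieties of affine vertex algebras, {\em Adv. Math.} {\bf 320} (2017), 157--209.
\bibitem{am2} T. Arakawa and A. Moreau, On the irreducibility of associated varieties of W-algebras, {\em J. Algebra} {\bf 500} (2018), 542--568.
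\bibitem{bkv} B. Bakalov, V. Kac and A. Voronov, Cohomology of conformal algebras, {\em Commun. Math. Phys.} {\bf 200} (1999), 561--598.
\bibitem{bmr} C. Beem, C. Meneghelli and L. Rastelli, Free field realizations from the Higgs branch, {\em JHEP} {\bf 09} (2019), 058.
\bibitem{bil} Y. Billig, Representations of the twisted Heisenberg--Virasoro algebra at level zero, {\em Canad. Math. Bull.} {\bf 46} (2003), 529--537.
\bibitem{bg} K. Brown and I. Gordon, Poisson orders, symplectic reflection algebras and representation theory, {\em J. Reine Angew. Math.} {\bf 559} (2003), 193--216.
\bibitem{dm-galois} C. Dong and G. Mason, On quantum Galois theory, {\em Duke Math. J.} {\bf 86} (1997), 305--321.
\bibitem{dm-local} C. Dong and G. Mason, Local and semilocal vertex operator algebras, {\em J. Algebra} {\bf 280} (2004), 350--366.
\bibitem{dm-eff} C. Dong and G. Mason, Rational vertex operator algebras and the effective central charge, {\em Int. Math. Res. Not.} (2004), 2989--3008.
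\bibitem{dm-shift} C. Dong and G. Mason, Shifted vertex operator algebras, {\em Math. Proc. Cambridge Philos. Soc.} {\bf 141} (2006), 67--80.
\bibitem{es} P. Etingof and T. Schedler, Poisson traces and D-modules on Poisson varieties, {\em Geom. Funct. Anal.} {\bf 20} (2010), 958--987.
\bibitem{flm} I. Frenkel, J. Lepowsky and A. Meurman, {\em Vertex Operator Algebras and the Monster}, Academic Press, 1988.
\bibitem{gai} D. Gaiotto, Asymptotically free $N=2$ theories and irregular conformal blocks, arXiv:0908.0307.
\bibitem{gin} V. Ginzburg, On primitive ideals, {\em Selecta Math.} {\bf 9} (2003), 379--407.
\bibitem{jos} A. Joseph, On the associated variety of a primitive ideal, {\em J. Algebra} {\bf 93} (1985), 509--523.
\bibitem{kal} D. Kaledin, Symplectic singularities from the Poisson point of view, {\em J. Reine Angew. Math.} {\bf 600} (2006), 135--156.
\bibitem{li-form} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, {\em J. Pure Appl. Algebra} {\bf 96} (1994), 279--297.
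\bibitem{li-ab} H. Li, Abelianizing vertex algebras, {\em Commun. Math. Phys.} {\bf 259} (2005), 391--411.
\bibitem{lw} H. Li and Q. Wang, On vertex algebras and their modules associated with even lattices, arXiv:0802.0173.
\bibitem{my} G. Mason and G. Yamskulna, On the structure of $\N$-graded vertex operator algebras, in {\em Developments and Retrospectives in Lie Theory}, Springer, 2014.
\bibitem{mr} J. McConnell and J. Robson, {\em Noncommutative Noetherian Rings}, Amer. Math. Soc., 2001.
\bibitem{mor} Y. Moriwaki, On classification of conformal vectors in vertex operator algebra and the vertex algebra automorphism group, {\em J. Algebra} {\bf 546} (2020), 689--702.
\bibitem{nam} Y. Namikawa, Equivalence of symplectic singularities, {\em Kyoto J. Math.} {\bf 53} (2013), 483--514.
\bibitem{rie} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.
\bibitem{syz} P. Shan, W. Yan and Q. Zhao, Associated varieties of simple affine vertex algebras at rational levels, arXiv:2606.08990.
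\bibitem{zhu} Y. Zhu, Modular invariance of characters of vertex operator algebras, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.
\end{thebibliography}

\end{document}
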